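\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\newenvironment{mat}{\left(\begin{smallmatrix}}{\end{smallmatrix}\right)}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
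\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\rb}{\bar\rho}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\newcommand{\GQp}{\mathscr{G}_{\bQ_p}}

\begin{document}

\title[A supersingular $p$-adic Shimura correspondence]{A $p$-adic Shimura correspondence for genuine supersingular representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq 7$. We classify, in terms of two-dimensional Galois representations, the absolutely irreducible admissible unitary genuine Banach space representations of the two-fold metaplectic cover of $\GL_2(\bQ_p)$ whose reduction contains a regular supersingular representation. The correspondence interpolates the classical one and is realized in completed cohomology. It is birational but not bijective: the relevant Bernstein center is the conifold, the Galois deformation spaces form a small resolution of it, and the exceptional curve consists of twists of tame potentially Barsotti--Tate representations.
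\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The $p$-adic local Langlands correspondence and the metaplectic group}
The absolutely irreducible non-ordinary admissible unitary Banach space representations of $G=\GL_2(\bQ_p)$ are in bijection with the absolutely irreducible two-dimensional representations of $\GQp=\operatorname{Gal}(\ol\bQ_p/\bQ_p)$, by work of Berger--Breuil \cite{BB}, Colmez \cite{Col}, Pa\v{s}k\={u}nas \cite{Pas13} and Colmez--Dospinescu--Pa\v{s}k\={u}nas \cite{CDP}. Behind this bijection lies an integral statement. For $p\geq5$, the blocks of mod-$p$ representations are indexed by semisimple mod-$p$ Galois representations, and the center of a block is a pseudo-deformation ring \cite{Pas13}. After fixing a determinant, the indexing set is a chain of projective lines, see \cite{DEG}.

For the two-fold metaplectic cover $\wt G$ of $G$, Witthaus classified the irreducible genuine mod-$p$ representations \cite{W1} and extended Colmez's functor to them \cite{W2}. On the global side, Ramsey \cite{Ram} interpolated the Shimura lifting along the eigencurve, and Hill and Loeffler \cite{HL} developed completed cohomology for covering groups.

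\subsection{Motivation and goal}
Both \cite{W1} and \cite{W2} are motivated by a question in characteristic zero: can the genuine unitary Banach space representations of $\wt G$ be described by Galois representations, and is there a $p$-adic version of Flicker's local Shimura correspondence \cite{Fli}? We answer this for representations with supersingular reduction, leaving out one pair of supersingular representations and their twists.

The answer differs from the one for $G$. It is suggested in \cite{W1} that a $p$-adic correspondence should induce a semisimple one modulo $p$. We find instead that one semisimple genuine representation corresponds to a whole projective line of mod-$p$ Galois representations, almost all of them reducible. The point on this line is recorded by an extension class.

\subsection{Results}
Let $p\geq7$, let $k\supset\bF_{p^2}$ be a finite field, and put $\cO=W(k)$ and $L=\cO[1/p]$. Once a central character is fixed, genuine representations of $\wt G$ are equivalent to genuine representations of $H=\wt{\SL}_2(\bQ_p)$, see Section \ref{recollection}. We state the results for $H$.

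Fix an integer $1\leq s\leq\frac{p-3}{2}$. Let $\pi_-$ and $\pi_+$ be the genuine supersingular $k$-representations of $H$ with $\SL_2(\bZ_p)$-socles $\Sym^s$ and $\Sym^{p-1-s}$. We call these \emph{regular}. As $s$ varies, they account for all genuine supersingular representations of $\wt G$ up to twist, except those denoted $\tilde\pi(0,0)$ and $\tilde\pi(p-1,0)$ in \cite{W2}. Let $\fB$ be the category of smooth $\cO[H]$-modules which are unions of finite length submodules with constituents in $\{\pi_+,\pi_-\}$.

Consider the quiver with vertices $+,-$, arrows $x_0,x_1$ from $+$ to $-$ and arrows $y_0,y_1$ from $-$ to $+$. The \emph{conifold algebra} $A$ is its completed path algebra over $\cO$ modulo
\begin{equation}\label{relations}
x_0y_jx_1=x_1y_jx_0,\qquad y_0x_iy_1=y_1x_iy_0\qquad(i,j\in\{0,1\}).
\end{equation}
It is finite over its center
\[
\cZ=\cO\ps{z_{00},z_{01},z_{10},z_{11}}/(z_{00}z_{11}-z_{01}z_{10}),\qquad z_{ij}=x_iy_j+y_jx_i .
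\]

\begin{thm}\label{thmA}
The category $\fB$ is anti-equivalent to the category of compact $A$-modules. The representations $\pi_-$ and $\pi_+$ lift uniquely to unitary Banach space representations $\Pi_-$ and $\Pi_+$. These are dual to spaces of bounded forms of weight $\frac12$ and $\frac32$ on Drinfeld's upper half plane.
\end{thm}

Let $\cY\subset\bP^1_{\cZ}$ be the small resolution of $\operatorname{Spec}\cZ$ defined by $q_1z_{0j}=q_0z_{1j}$ for $j=0,1$. It is an isomorphism away from the vertex $\{z_{ij}=0\}$, over which the fiber is $\bP^1_\cO$. Its closed points $q=[q_0:q_1]$ parametrize the non-split extensions $0\to\pi_+\to\kappa_q\to\pi_-\to0$, and by the theorem $\wh\cO_{\cY,q}$ is the universal deformation ring of $\kappa_q$.

All local Galois representations below are two-dimensional with trivial determinant. Let $\varepsilon$ be the cyclotomic character, $\omega$ its reduction, $\eta=\omega^{(p-1)/2}$, and $\mu_\lambda$ the unramified character with $\mu_\lambda(p)=\lambda$. Let $\rb[j]$ be the irreducible representation on which inertia acts through $\omega_2^{\pm(p-1)j}$. The set
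\[
\cC_s=\{\rb[s],\,\rb[s+1]\}\cup\{\omega^s\mu_\lambda\oplus\omega^{-s}\mu_{\lambda}^{-1}:\lambda\in\bar k^\times\}
\]
is one of the projective lines mentioned above. For $\rb\in\cC_s$, let $R_{\rb}$ be its pseudo-deformation ring.

The group $\SL_2(\bQ_p)$ has two standard maximal compact subgroups $K_0$ and $K_1$, and the cover splits over both. A \emph{weight} is a pair $\nu=(i,r)$ with $i\in\{0,1\}$, $r\geq0$ and $r\equiv s+i\frac{p-1}{2}\bmod2$. It stands for the algebraic representation $\Sym^r$ of $K_i$, which has a spherical Hecke operator $\sT$. For $a\in\ol L$ with $v(a)>0$, the classical Shimura correspondence and the doubling of infinitesimal characters match
\[
\pi(\nu,a)=\cInd_{\wt K_i}^H(\Sym^r)/(\sT-a)\qquad\text{with}\qquad V(\nu,a)=V_{2r+3,a}\otimes\varepsilon^{-r-1}\eta^i .
\]
Here $V_{2r+3,a}$ is the usual crystalline representation with Hodge--Tate weights $0,2r+2$ and Frobenius trace $a$. Our main result is that this matching interpolates.

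\begin{thm}\label{thmB}
There are a unique bijection $\cC_s\to\bP^1(\bar k)$, $\rb\mapsto q(\rb)$, and unique isomorphisms
\[
\sh\colon R_{\rb}\xrightarrow{\ \cong\ }\wh\cO_{\cY,q(\rb)}
\]
with the following property. For a lift $\rho$ of $\rb$ to characteristic zero, let $\Pi(\rho)$ be the Banach space representation lifting $\kappa_{q(\rb)}$ which corresponds to $\rho$ under $\sh$. Then $\Pi(\rho)$ contains the weight $\nu$ if and only if $\rho\cong V(\nu,a)$ for some $a$, and in this case $\sT$ acts by $a$.
\end{thm}

Let $\langle\varepsilon\rangle$ be the pro-$p$ part of $\varepsilon$ and put $m=s-p(s+1)$. We call $\rho$ \emph{exceptional} if $\rho\otimes\langle\varepsilon\rangle^{1/2}$ is potentially crystalline with Hodge--Tate weights $0,1$ and inertial type $[\omega_2]^m\oplus[\omega_2]^{pm}$. Such representations have reduction in $\cC_s$ by \cite{Sav}.

\begin{thm}\label{thmC}
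\begin{enumerate}
\item[{\rm(i)}] The isomorphisms $\sh$ identify the exceptional representations with the exceptional curve of $\cY$. For these, $\Pi(\rho)$ is a non-split extension of $\Pi_-$ by $\Pi_+$.
\item[{\rm(ii)}] Over $\ol L$ and up to isomorphism, $\rho\mapsto\Pi(\rho)$ is a bijection
\[
\left\{\begin{array}{c}\text{Semisimple}\\ \text{non-exceptional $\rho$}\\ \text{with reduction in $\cC_s$}\end{array}\right\}
\cong
\left\{\begin{array}{c}\text{Absolutely irreducible admissible unitary}\\ \text{Banach space representations $\Pi\not\cong\Pi_\pm$}\\ \text{whose reduction has a subquotient $\pi_\pm$}\end{array}\right\}.
\]
\item[{\rm(iii)}] If $V(\nu,a)$ has reduction in $\cC_s$ and the smooth part of $\pi(\nu,a)$ is an irreducible principal series, then $\Pi(V(\nu,a))$ is the universal unitary completion of $\pi(\nu,a)$.
\end{enumerate}
\end{thm}

In particular, reducible $\rho$ give irreducible Banach space representations. Witthaus's functor sends the reduction of each $\Pi(\rho)$ to an object of dimension eight, the dimension anticipated in \cite{W2}, while for $\Pi_\pm$ the dimension is four. Local-global compatibility is proved in Theorem \ref{thmD}.

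The proof has three parts. Sections \ref{sec2} and \ref{sec3} show by local arguments that $\fB$ is governed by a quotient of $A$. Sections \ref{sec4} and \ref{sec5} study the Galois side and construct a patched module for the cover of a definite quaternion algebra. Section \ref{sec6} compares the two, in the spirit of \cite{CEG2}, and finds the exceptional curve by approximating the character of a cuspidal type.

\subsection{Outlook}
We do not treat $p\leq5$, the non-regular pair, or representations whose reduction consists of principal series. For the non-regular pair we expect a worse singularity, since the even Weil representations provide further lifts. By \cite{VdB}, the algebra $A$ is derived equivalent to $\cY$. This suggests a categorical form of Theorem \ref{thmB} along the lines of \cite{DEG}, in which one of $\pi_\pm$ is a sheaf placed in a non-zero degree.

\subsection{Conventions and notations}
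We enlarge $k$ whenever convenient. The letter $L'$ denotes a finite extension of $L$, with ring of integers $\cO'$. Pontryagin duality is written $(-)^\vee$, and $\Pi(M)=\Hom^{\rm cts}_\cO(M,L)$ for a compact $\cO$-module $M$. If $V$ is a representation of a compact group $C$ acting on $M$, we put $M(V)=M\,\wh\otimes_{\cO\ps C}V$. Thus $M(V)^\vee=\Hom_C(V,M^\vee)$, and $M(-)$ is exact if $M$ is projective over $C$.

We put $K=\GL_2(\bZ_p)$, $\sw=\begin{mat}0&1\\p&0\end{mat}$, $K_0=\SL_2(\bZ_p)$, $K_1=\sw K_0\sw^{-1}$ and $I=K_0\cap K_1=I_1\rtimes\Delta$, with $I_1$ pro-$p$ and $\Delta\cong\bF_p^\times$. Let $\chi_r$ be the character $\diag([x],[x]^{-1})\mapsto x^r$. We write $u^\pm(x)$ for the upper and lower unipotent matrices, put $e=u^+(1)-1$ and $f=u^-(p)-1$, and let $\fm=(e,f)$ be the maximal ideal of $k\ps{I_1}$. The standard representation has basis $X,Y$. Characters of $\GQp$ and of $\bQ_p^\times$ are identified so that $\varepsilon(z)=z|z|$.

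\section{Genuine representation theory}\label{sec2}

In this section we compute the extensions of irreducible representations by a regular supersingular one. The main point is that there are no self-extensions.

\subsection{Recollection}\label{recollection}
Let $Z$ be the center of $G$. The group $\wt Z$ is abelian and centralizes $H$. The quotient $\wt G/\wt ZH$ permutes simply transitively the four characters of $\wt Z$ extending a given genuine central character $\zeta$ of $\wt G$. Hence, for any such extension $\tilde\zeta$, the eigenspace functor $\Pi\mapsto\Pi_{\tilde\zeta}$ is an equivalence from representations of $\wt G$ with central character $\zeta$ to representations of $H$ with central character given by $\tilde\zeta$.

We take $\zeta(z^2)=\varepsilon(z)^{2s}$ and $\tilde\zeta(z)=z^s$ for $z\in\bZ_p^\times$. For a weight $\nu=(i,r)$, fix a character $\psi_\nu$ of $\bQ_p^\times$ with $\psi_\nu(p)=1$ and $\psi_\nu^2=\varepsilon^{s-r}\eta^i$. Frobenius reciprocity gives
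\[
\Hom_K(\Sym^r\otimes\psi_\nu\circ\det,\Pi)=\Hom_{K_i}(\Sym^r,\Pi_{\tilde\zeta}).
\]
We let $\sT$ correspond to the integral operator $\wt T$ of \cite{W1} for $\Pi\otimes\psi_\nu^{-1}\circ\det$, which is given by the double coset of $\diag(1,p^{-2})$.

The splittings of $H$ over $K_0$ and $K_1$ differ on $I$ by the quadratic character of $\Delta$. So a genuine representation of $H=\wt K_0*_{\wt I}\wt K_1$ is a space with actions of $K_0$ and $K_1$ which differ on $I$ by this character. We embed $I$ through $K_0$.

The genuine pro-$p$ Iwahori Hecke algebra is generated by $\Delta$ and the standard operators $T_0,T_1$ supported on $\wt K_0,\wt K_1$. Let $1\leq r\leq p-2$ and $r\neq\frac{p-1}{2}$. Then $T_i$ takes $\chi_r$-eigenvectors to $\chi_{-r}$-eigenvectors, and $T_i^2=\pm p$ on them. Define $1\leq r'\leq p-2$ by $r+r'\in\{\frac{p-1}{2},\frac{3(p-1)}{2}\}$. Translated to $H$, the results of \cite{W1}, see also \cite[\S2, \S5]{W2}, include the following.
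\begin{enumerate}
\item[(W1)] An admissible genuine representation is the union of its subrepresentations of finite length. The functor $(-)^{I_1}$ and its left adjoint give inverse bijections between irreducible genuine $\bar k$-representations and simple Hecke modules.
\item[(W2)] Let $\pi_r$ correspond to the character $\chi_r$ with $T_0=T_1=0$. Its $I_1$-invariants generate $\sigma_0=\Sym^r(k^2)$ under $K_0$ and $\sigma_1=\Sym^{r'}(k^2)$ under $K_1$. The operator $\sT$ is injective on $\cInd\sigma_i$, and its cokernel is a non-split extension of $\pi_r$ by $\pi_{p-1-r}$.
\item[(W3)] For fixed $\nu$ and all but finitely many $a$, the smooth part of $\pi(\nu,a)$ is an irreducible principal series.
\end{enumerate}
Thus $\pi_-=\pi_s$ and $\pi_+=\pi_{p-1-s}$. We denote their $K_i$-socles by $\sigma_i^\pm$.

\subsection{Lifts modulo $p^2$}
Let $\tau$ be a smooth $k$-representation of $I$ and let $v\in\tau^{I_1}$ be a $\Delta$-eigenvector. By a \emph{lift} we mean a smooth representation $\tilde\tau$ of $I$, free over $\cO/p^2$, whose reduction is identified with a subrepresentation of $\tau$ containing $v$. It defines a class $[\tilde\tau]\in\Ext^1_{\cO[I]}(kv,\tau)$.

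\begin{definition}
A lift has \emph{signature} $(\alpha,\beta)\in k^2$ if $v$ lifts to a $\Delta$-eigenvector $\tilde v$ with $e\tilde v,f\tilde v\in p\cdot\tau[\fm^2]$, $ef\tilde v=\alpha p\tilde v$ and $fe\tilde v=\beta p\tilde v$.
\end{definition}

\begin{lem}\label{signature}
Assume that the character of $v$ occurs only once in $\tau[\fm^3]$. If lifts $\tilde\tau_j$ have signatures $(\alpha_j,\beta_j)$ and $\sum c_j[\tilde\tau_j]=0$, then $\sum c_j(1,\alpha_j,\beta_j)=0$. The same holds with $\Delta$ replaced by the diagonal torus of $\GL_2(\bF_p)$.
\end{lem}

\begin{proof}
The Baer sum contains an eigenvector $u$ above $v$ with $pu=\sum c_jv$, $eu=\sum c_je\tilde v_j$ and $fu=\sum c_jf\tilde v_j$. If it splits, then $u$ differs from an $I_1$-invariant vector killed by $p$ by an element of $\tau$ with the character of $v$. This element lies in $\tau[\fm^3]$, hence in $kv$. So $pu=eu=fu=0$.
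\end{proof}

\subsection{Half-integral weight on Drinfeld's upper half plane}
Let $\wh\Omega$ be the semistable formal model of the upper half plane over $\cO$. Its special fiber is a tree of projective lines, its only global functions are the constants, and line bundles on it are classified by their degrees on the components \cite[Th\'eor\`eme 2.2]{Jun}. Equivariant line bundles of integral weight are studied in \cite{GK} and \cite{Jun}. For $r,r'$ as above, let $\cL$ be the line bundle of degree $r$ on the components of the type of $K_0$ and of degree $r'$ on the others.

\begin{prop}\label{drinfeld}
The bundle $\cL$ carries a genuine action of $H$, and $H^0(\wh\Omega,\cL)$ is an $\cO$-flat lift of $\pi_r^\vee$. The resulting lift of $\pi_r$ to $\cO/p^2$ has signature $(r(r'+1),r'(r+1))$.
\end{prop}

\begin{proof}
The $\SL_2(\bQ_p)$-translates of the lattices $\langle X,Y\rangle$ and $\langle X,pY\rangle$ generate equivariant integral models $\cL_0$ and $\cL_1$ of $\cO(1)$, of degrees $(1,-p)$ and $(-p,1)$. Put $N=p^2-1$, $d=-(r+pr')/N$ and $d'=-(r'+pr)/N$. Then $\cL^N\cong\cL_0^{Nd}\otimes\cL_1^{Nd'}$ is equivariant. In this sense $\cL$ has weight $-d-d'=\frac{r+r'}{p-1}\in\{\frac12,\frac32\}$.

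An isomorphism of line bundles on the special fiber is determined by its restriction to one component. So $K_i$ acts on $\cL/p$ in a unique way extending its standard action on the component it fixes. As $p\nmid N$, this action has a unique lift to $\cL$ inducing the given action on $\cL^N$. The two actions of $I$ differ by a character of order dividing $N$. On the fiber at the node fixed by $I$ it is seen to be $\chi_{r+r'}$, which is quadratic. Hence $H$ acts genuinely.

Since the degrees are non-negative and the dual graph is a tree, $H^1(\cL/p)=0$. So $H^0(\cL)/p=H^0(\cL/p)$. The dual of this space is the cokernel of $\cInd_{\wt I}^H\chi_r\to\cInd\sigma_0\oplus\cInd\sigma_1$. This is the universal representation generated by an $I_1$-invariant $\chi_r$-eigenvector $v$ killed by $T_0$ and $T_1$, so it is $\pi_r$ by (W1). The vector $v$ is evaluation at the node.

The completed local ring at the node is $\cO\ps{\xi_0,\xi_1}/(\xi_0\xi_1-p)$, where $\xi_0=X/Y$ and $\xi_1=pY/X$. There $\cL$ has a generator $\mathsf s=Y^dX^{d'}$, and
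\[
u^+(b)(\xi_1^j\mathsf s)=(1+b\xi_0)^{d+j}\xi_1^j\mathsf s,\qquad u^-(pb)(\xi_0^j\mathsf s)=(1+b\xi_1)^{d'+j}\xi_0^j\mathsf s\qquad(j\in\bZ).
\]
Expand sections in the topological basis $\mathsf s,\xi_0^j\mathsf s,\xi_1^j\mathsf s$ ($j\geq1$), and let $\tilde v,\xi_0^*,\xi_1^*$ be the coefficients of $\mathsf s,\xi_0\mathsf s,\xi_1\mathsf s$. Modulo $p^2$ we get $e\tilde v=-p(d+1)\xi_1^*$ and $f\tilde v=-p(d'+1)\xi_0^*$. Modulo $p$ we get $e\xi_0^*=-dv$, $f\xi_1^*=-d'v$ and $f\xi_0^*=e\xi_1^*=0$. Since $d\equiv r$ and $d'\equiv r'\bmod p$, the signature is as claimed.
\end{proof}

We define $\Pi_\pm=\Pi(H^0(\wh\Omega,\cL))$, with $r$ chosen so that $\pi_r=\pi_\pm$.

\begin{lem}\label{H1}
The character $\chi_r$ occurs once in $\pi_r[\fm^3]$. The space $H^1(I_1,\pi_r)$ is $\chi_r$-isotypic of dimension at most two.
\end{lem}

\begin{proof}
Cutting the tree at the central edge gives $\pi_r/kv=M_0\oplus M_1$ with both summands infinite dimensional. The representation at a vertex is spanned by the translates of $v$ attached to its $p$ outer edges, and $u^+(\bZ_p)$ is transitive on the edges at a given distance on the side of $K_0$. So $M_0$ is an increasing union of cyclic $k\ps e$-modules. Likewise $M_1$ is an increasing union of cyclic $k\ps f$-modules. It follows that $\pi_r[\fm^{j+1}]/\pi_r[\fm^j]=\chi_{r-2j}\oplus\chi_{r+2j}$ for $j\geq1$. As $p\geq7$, this proves the first claim.

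The ring $U=\operatorname{gr}_\fm k\ps{I_1}$ is generated by $e$ and $f$, and $ef-fe$ is central in it, see \cite[\S5.3]{BHHMS}. Write $\pi_r^\vee=k\ps{I_1}/J$. By the first claim, $\operatorname{gr}J$ contains $ef$ and $fe$. The quotient $U/(Uef+Ufe)$ is spanned by the powers of $e$ and of $f$, so counting dimensions gives $\operatorname{gr}J=Uef+Ufe$. Hence $J$ is generated by two $\Delta$-invariant elements.
\end{proof}

\subsection{Extensions}

\begin{prop}\label{ext}
\begin{enumerate}
\item[{\rm(i)}] The representation $\pi_r$ has no non-split $k$-linear self-extension.
\item[{\rm(ii)}] No flat lift of the $H$-representation $\pi_r$ to $\cO/p^2$ contains $\Sym^r((\cO/p^2)^2)$ as a $K_0$-subrepresentation lifting $\sigma_0$.
\item[{\rm(iii)}] If $\tau\not\cong\pi_r$ is irreducible, then $\Ext^1_H(\tau,\pi_r)=0$ unless $\tau\cong\pi_{p-1-r}$. In that case a basis vector of $\tau^{I_1}$ lifts uniquely to an $I_1$-invariant eigenvector $v'$ in any extension, and $(T_0v',T_1v')$ defines an isomorphism $\Ext_H^1(\tau,\pi_r)\cong kv\oplus kv$.
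\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{H1}, the space $\Ext^1_{\cO[I]}(kv,\pi_r)$ has dimension at most three. Let $V_i$ be the image in it of $\Ext^1_{\cO[K_i]}(\sigma_i,\pi_r)$. We claim that $V_i$ does not contain the class of the lift $(\cO/p^2)v$ with trivial $I_1$-action. Otherwise some extension of $\sigma_i$ by $\pi_r$ contains an $I_1$-invariant eigenvector $u$ above $v$ with $pu\neq0$. Then $T_iu$ lies in $\pi_r^{I_1}$ and has character $\chi_{-r}\neq\chi_r$. So it vanishes, contradicting $T_i^2u=\pm pu$.

The algebraic lifts of $\sigma_0$ and $\sigma_1$ give classes $n_0\in V_0$ and $n_1\in V_1$ of signatures $(r,0)$ and $(0,r')$. Proposition \ref{drinfeld} gives a class $n_*\in V_0\cap V_1$. We have
\[
\det\begin{pmatrix}1&r&0\\1&r(r'+1)&r'(r+1)\\1&0&r'\end{pmatrix}=rr'(r+r'+1)\not\equiv0\bmod p,
\]
so the three classes are independent by Lemma \ref{signature}. (For the linear group one has $r+r'=p-1$, and the determinant vanishes.) Therefore $V_i=\langle n_i,n_*\rangle$ and $V_0\cap V_1=kn_*$.

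A lift as in (ii) would give $n_0\in V_1$, which is false. The class of a $k$-linear self-extension lies in $kn_*$ and is represented by a module killed by $p$, so it is zero. Thus $v$ lifts to an $I_1$-invariant eigenvector. As above it is killed by $T_0$ and $T_1$, so the extension splits.

For (iii) we may extend scalars. The simple module $\tau^{I_1}$ is not $\chi_r$-isotypic. By Lemma \ref{H1}, some and hence every vector in it lifts to an $I_1$-invariant vector of a given extension. By (W1), $\Ext^1_H(\tau,\pi_r)$ therefore embeds into the group of extensions of Hecke modules. That group vanishes unless $\Delta$ acts on $\tau^{I_1}$ through $\chi_{\pm r}$ and the element $T_0T_1+T_1T_0$, which is central on this factor of the Hecke algebra, acts by zero. Then $T_0$ and $T_1$ generate a nilpotent ideal, so $\tau^{I_1}=\chi_{-r}$. In this case $(T_0v',T_1v')$ classifies the extensions of Hecke modules, and both coordinate axes are attained by (W2).
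\end{proof}

For $q=[q_0:q_1]$, let $\kappa_q$ be the extension of $\pi_-$ by $\pi_+$ with $T_iv'=q_iv$. We identify $q\in k$ with $[q:1]$. By (W2), and by (W1) and right exactness of the left adjoint,
\begin{equation}\label{presentation}
\begin{gathered}
\kappa_0=\cInd\sigma_0^-/\sT,\qquad\kappa_\infty=\cInd\sigma_1^-/\sT,\\
\kappa_q=\operatorname{coker}\big(T_0-qT_1\colon\cInd^H_{\wt I}\chi_{-s}\to\cInd^H_{\wt I}\chi_s\big)\qquad(q\neq0,\infty).
\end{gathered}
\end{equation}

\section{Unitary completions}\label{sec3}

We now bound the size of completions of locally algebraic principal series, and deduce that the relations \eqref{relations} hold in $\fB$.

\subsection{A bound on the length}
Let $\tau$ be an irreducible smooth genuine principal series of $H$ over $L'$ with $\mathcal J=\tau^{I_1}\neq0$, and let $r\geq0$. Fix $h\in H$ above $\diag(p,p^{-1})$ and let $U=\sum_{b\bmod p^2}u^+(b)h$ act on $\mathcal J\cong\mathcal J\otimes X^r\subset\tau\otimes\Sym^r$. The Bruhat filtration of $\tau$ shows that $\dim\mathcal J=2$, that $v(\det U)=2r+2$, that $\mathcal J$ generates $\tau$ under the Borel subgroup, and that the twisted Jacquet module of $\tau$ for any non-trivial character is one-dimensional.

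We say that the \emph{slopes are positive} if both eigenvalues of $U$ have positive valuation. This holds if $\tau\otimes\Sym^r$ embeds into a unitary Banach space representation with reduction in $\fB$. Indeed, the eigenvalues are then integral. A unit eigenvalue would give a $U$-eigenvector in the reduction which is fixed by the upper triangular part of $I_1$, and hence, after applying a high power of $U$, by $I_1$. But $U$ is locally nilpotent on the $I_1$-invariants of objects of $\fB$.

The proof below uses the description of completions by distributions from \cite{BB} and a determinant argument in the style of Perrin-Riou.

\begin{prop}\label{length}
Assume that the slopes are positive. If $\Pi\neq0$ is a unitary Banach space representation in which $\tau\otimes\Sym^r$ is dense, then its reduction $\ol\Pi$ has length at most two.
\end{prop}

\begin{proof}
Identify $\Sym^r$ with polynomials by $X\mapsto1$, $Y\mapsto-x$. Let $\mathrm{LP}$ be the space of locally polynomial functions of degree at most $r$ on $\bZ_p$. There is a map $\iota\colon\mathrm{LP}\otimes\mathcal J\to\tau\otimes\Sym^r$ with
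\begin{equation}\label{iota}
\mathbf 1_{b+p^{2n}\bZ_p}(x)\Big(\frac{x-b}{p^{2n}}\Big)^j\otimes U^n\phi\longmapsto u^+(b)h^n(\phi\otimes x^j).
\end{equation}
It is the tensor product of the corresponding map $\iota_0$ for $r=0$ with the identity of $\Sym^r$. Let $\Pi^+\subset\Pi$ be the closure of its image and $\mathcal M$ the unit ball in the dual of $\Pi^+$. We show that $\mathcal M$ embeds into $\cO'\ps e^2$. All bounds will be uniform in $\mu\in\mathcal M$.

Put $Q_n=(1+e)^{p^{2n}}-1$. The restriction of $\mu\circ\iota$ to functions which are polynomial on the cosets of $p^{2n}\bZ_p$ has an Amice transform modulo $Q_n^{r+1}$. Let $\cA_n\in L'[e]\otimes\mathcal J^*$ be its representative of least degree. By \eqref{iota} and unitarity, $U^n\cA_n$ has bounded coefficients. Hence $\cA_{n+1}-\cA_n=Q_n^{r+1}U^{-n-1}\mathcal B_n$ with $\mathcal B_n$ bounded. Let $\|\cdot\|_l$ be the supremum norm on $v(e)\geq p^{-2l}$. Then $\|Q_n\|_l\leq p^{-2(n-l)}$ for $n\geq l$, and $p^{2r+2}U^{-1}$ is topologically nilpotent. So $\cA_n$ converges on the open unit disc to a function $\cA_\mu$ with $\|U^l\cA_\mu\|_l$ bounded in $l$. It is the only function of this growth congruent to every $\cA_n$. Therefore $\mu\mapsto\cA_\mu$ is injective, $\cO'\ps e$-linear and compatible with the diagonal subgroup $\Gamma$ of $I_1$.

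Let $\psi$ be a non-trivial smooth character of $\bZ_p$. The vectors $\iota_0(\psi\otimes\phi)$ are eigenvectors for $u^+(\bZ_p)$ and are fixed by the stabilizer of $\psi$ in $\Gamma$. This stabilizer permutes transitively the extensions of $\psi$ to $\bQ_p$. So these vectors are determined by their images in a single twisted Jacquet module, and $\iota_0(\psi\otimes\phi)=0$ for some $\phi\neq0$. Consequently $\langle\cA_\mu,\phi\rangle$ vanishes to order $r+1$ at $e=\psi(1)-1$ for every $\mu$. It follows that
\[
\delta(\mu,\mu')=\det(\cA_\mu,\cA_{\mu'})\cdot\big(e/\log(1+e)\big)^{r+1}
\]
is holomorphic. It is bounded, because $\|\det(\cA_\mu,\cA_{\mu'})\|_l=O(p^{2l(r+1)})$.

If $\delta$ vanished identically, all $\cA_\mu$ would lie on one line defined over the field of meromorphic functions. This line would be $\Gamma$-invariant and therefore constant. Then some $\phi\otimes X^r\neq0$ would be killed by all $\mu$, which is absurd. So we may choose $\mu_1,\mu_2$ with $\delta(\mu_1,\mu_2)\neq0$. A multiple of $\mu\mapsto(\delta(\mu,\mu_1),\delta(\mu,\mu_2))$ is the required embedding.

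Thus the dual of the reduction $\ol\Pi{}^+\subset\ol\Pi$ is a finitely generated module of rank at most two over the power series ring in $e$. We have $h\Pi^+\subset\Pi^+$, and $\bigcup_nh^{-n}\Pi^+$ contains $\tau\otimes\Sym^r$. Hence $\ol\Pi=\bigcup_nh^{-n}\ol\Pi{}^+$, and the same equality holds on the graded pieces of any finite $H$-stable filtration. Non-zero smooth genuine representations are infinite dimensional, since $H$ is generated by unipotent elements. So each non-zero graded piece of $\ol\Pi$ induces an infinite dimensional piece of $\ol\Pi{}^+$, and contributes at least one to the rank.
\end{proof}

\subsection{The conifold relations}
By Proposition \ref{ext} (iii), the injective envelopes of $\pi_\pm$ in the category of all locally finite smooth genuine $\cO[H]$-modules lie in $\fB$. Let $P_\pm$ be their duals and let $\fC$ be the category dual to $\fB$. As in \cite[\S2]{Pas13}, the functor
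\[
M\longmapsto(m_+,m_-),\qquad m_\pm=\Hom_\fC(P_\pm,M),
\]
identifies $\fC$ with the category of compact modules over $E=\End(P_+\oplus P_-)^{\rm op}$. By Proposition \ref{ext}, the ring $E$ is a quotient of the completed path algebra of the quiver in the introduction. We choose the arrows so that $\kappa_q^\vee$ is the module $(k,k)$ with $x_i=q_i$ and $y_j=0$.

\begin{prop}\label{AtoE}
The relations \eqref{relations} hold in $E$. Thus $E$ is a quotient of $A$.
\end{prop}

\begin{proof}
We test them on locally algebraic vectors, following the method of \cite{CDP}. Let $\chi$ be the Teichm\"uller lift of $\chi_1$. The Hecke algebra of $(\wt I,\chi)$ is $L'[U^{\pm1}]$, and $\cInd\chi/(U-\alpha)$ is a principal series for each $\alpha\neq0$. It is irreducible because $\chi^2\neq1$.

Fix $r$ and $\alpha$. Let $X_\pm$ be the generalized $\alpha$-eigenspace in $\Hom_I(\chi\otimes\Sym^r,\Pi(P_\pm)\otimes L')$. Suppose that $X_+$ and $X_-$ together contain $d$ independent eigenvectors. Taking their direct sum and the closure of its image, we get a completion with $d$ independent maps to the $\Pi(P_\pm)\otimes L'$. Its reduction has length at least $d$, so $d\leq2$ by Proposition \ref{length}. If one of $X_\pm$ vanishes, the arrows act by zero. Otherwise both embed into the injective hull of $L'[U]/(U-\alpha)$. The arrows then extend to endomorphisms of this hull, and these commute. In both cases \eqref{relations} holds on $X_+\oplus X_-$.

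Let now $\tau\subset P_\pm^\vee$ have finite length. Embed it $K_i$-equivariantly into $C^\infty(K_i,L/\cO)^n$ for $i=0,1$. The two targets are isomorphic admissible injective $I$-modules, so by the Krull--Schmidt theorem there is an $\wt I$-isomorphism between them which is the identity on $\tau$. This glues them to an admissible representation $\mathcal Q\supset\tau$ of $H$, and $\tau\to P_\pm^\vee$ extends to $\mathcal Q$. As an $I$-representation, $\Pi(\mathcal Q^\vee)$ is a finite sum of copies of $C(I,L)$. So its $\chi\otimes\Sym^r$-isotypic subspaces are finite dimensional and span a dense subspace. The relations therefore kill the image of $\Pi(\mathcal Q^\vee)$ in $\Pi(P_\pm)$. As $\mathcal Q^\vee$ is torsion-free, they kill $\tau$.
\end{proof}

\subsection{A family of small weight}
Put $\nu_+=(0,p-1-s)$ and $\nu_-=(0,s)$.

\begin{lem}\label{family}
There are generators $\alpha_0,\alpha_1$ of the maximal ideal of $\cO\ps\sT$ such that, for every $a$ with $v(a)>0$, the universal unitary completion of $\pi(\nu_+,a)$ is given by a module of rank $(1,1)$ on which $x_i=\alpha_i(a)$.
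\end{lem}

\begin{proof}
Let $\mathcal W=\cInd\Sym^{p-1-s}(\cO^2)$. By (W2), for every Artinian quotient $B$ of $\cO\ps\sT$, the representation $\mathcal W\otimes_{\cO[\sT]}B$ is a flat deformation of an extension of $\pi_+$ by $\pi_-$. So the arrows $x_i$ are given by elements $\alpha_i$ of the maximal ideal, and specializing at $\sT=a$ gives the universal completion.

If the $\alpha_i$ do not generate the maximal ideal, they vanish in a quotient $B$ of length two. Then $\mathcal W\otimes B$ has a quotient which is a flat deformation of $\pi_+$. The case $B=\cO/p^2$ is excluded by Proposition \ref{ext} (ii). If $B=k[\sT]/\sT^2$, the deformation is trivial by Proposition \ref{ext} (i). This is impossible, as every map $\cInd\sigma_0^+\to\pi_+$ kills the image of $\sT$.
\end{proof}

\section{Galois representations}\label{sec4}

The purpose of this section is to show that the representations $V(\nu,a)$ defined over $\cO$ detect the whole tangent space of $R_{\rb}$. We do this on the automorphic side for the linear group $G$.

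\subsection{Recollection}\label{linear}
Let $\rb\in\cC_s$. The ring $R_{\rb}$ is a power series ring over $\cO$ in three variables. It is also the universal deformation ring of $\rb$ if $\rb$ is irreducible, and of either non-split extension with semisimplification $\rb$ otherwise \cite[Appendix B]{Pas13}.

For a weight $\nu=(i,r)$, let $R_{\rb}(\nu)$ be the reduced flat quotient parametrizing those $\rho$ for which $\rho\otimes\eta^i$ is crystalline with Hodge--Tate weights $\pm(r+1)$. None of them is reducible, since $r+1+i\frac{p-1}{2}\not\equiv s\bmod2$. So they are of the form $V(\nu,a)$. The generic fiber of $R_{\rb}(\nu)$ is a smooth curve or empty. On it, the Frobenius trace $a_p$ is \'etale and injective on points, because it determines the filtered module even with Artinian coefficients.

The known reductions in weights at most $2p+1$ \cite[Th\'eor\`eme 5.2.1]{Ber} and in slope one \cite[Theorem 1.1]{BGR} give the following.
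\begin{enumerate}
\item[(R1)] If $\nu=(0,r)$ with $r\leq p-1$ and $R_{\rb}(\nu)\neq0$, then $\nu=\nu_\pm$. All $V(\nu_-,a)$ reduce to $\rb[s+1]$, and all $V((1,\frac{p-1}{2}-s),a)$ reduce to $\rb[s]$.
\item[(R2)] The reduction of $V(\nu_+,a)$ depends only on $\ol{a/p}\in\bP^1(\bar k)$. This defines a bijection $\bP^1(\bar k)\to\cC_s$ with $0\mapsto\rb[s+1]$ and $\infty\mapsto\rb[s]$.
\item[(R3)] Let $r\geq p$, $r\equiv\pm s\bmod p-1$ and $n=2r+1$. Define $3\leq b\leq p-2$ by $b\equiv n\bmod p-1$. If $n\not\equiv b\bmod p$, every reducible member of $\cC_s$ with $\lambda\in k^\times$ is the reduction of $V((0,r),a)$ for some $a\in p\cO^\times$.
\end{enumerate}

Let $\kappa'$ be the supersingular representation of $G$ attached to $\rb$ if $\rb$ is irreducible. If $\rb=\delta\oplus\delta^{-1}$, let it be the non-split extension of $\pi_2'=\Ind(\delta^{-1}\otimes\delta\omega^{-1})$ by $\pi_1'=\Ind(\delta\otimes\delta^{-1}\omega^{-1})$. In that case $\kappa'$ and $\pi'_1$ have the same $I_1$-invariants \cite{BP}. Put
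\[
W_\nu=\Sym^{2r+1}\otimes(\varepsilon^{-r-1}\eta^i)\circ\det,\qquad\Theta=\Theta([\omega_2]^m)\otimes\langle\det\rangle^{-1/2},
\]
where $\Theta([\omega_2]^m)$ is the cuspidal representation of $\GL_2(\bF_p)$. Let $R_{\rb}^{\rm exc}$ be the reduced flat quotient parametrizing exceptional lifts. We use the following results of \cite{Col}, \cite{Pas13} and \cite[\S6]{Pas15}.
\begin{enumerate}
\item[(L1)] The ring $R_{\rb}$ is the universal deformation ring of $\kappa'^\vee$ with central character $\varepsilon^{-1}$. The universal deformation $N'$ realizes the $p$-adic Langlands correspondence, and $N'(-)$ is exact on $K$-modules with this central character.
\item[(L2)] For a Serre weight $\sigma$, the module $N'(\sigma)$ vanishes unless $\sigma\subset\kappa'$. Otherwise it is cyclic and isomorphic to a completion $k\ps{T-\lambda}$ of the Hecke algebra of $\sigma$.
\item[(L3)] The modules $N'(W_\nu)$ and $N'(\Theta)$ are faithful of generic rank one over $R_{\rb}(\nu)$ and $R_{\rb}^{\rm exc}$, respectively.
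\end{enumerate}

\begin{lem}\label{smooth}
The ring $R_{\rb}^{\rm exc}$ is a power series ring in one variable. If $\rb\neq\rb[s]$, then $R_{\rb}(\nu_+)=\cO\ps{a_p/p-c}$ for some $c\in\cO$, and it has the same special fiber as $R_{\rb}^{\rm exc}$. Moreover $R_{\rb[s+1]}(\nu_-)=\cO\ps{a_p}$.
\end{lem}

\begin{proof}
The reduction of $\Theta$ has constituents $\Sym^{2s-1}\otimes\det^{-s}$ and $\Sym^{p-2-2s}\otimes\det^s$, and exactly one of them lies in $\kappa'$. The reduction of $W_{\nu_+}$ has the same two constituents and also $\Sym^{p-2s}\otimes\det^{s-1}$, which lies in $\kappa'$ only for $\rb=\rb[s]$. The reduction of $W_{\nu_-}$ is the second Serre weight of $\rb[s+1]$. By (L1)--(L3), all three rings are power series rings in one variable, with the asserted special fibers. By (R1) and (R2), the functions $a_p/p-c$ and $a_p$ induce bijections of the open unit disc. So they are coordinates.
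\end{proof}

\subsection{Tangent vectors}
Two $\cO$-points $\mathfrak x,\mathfrak x'$ of a local $\cO$-algebra define a tangent vector $(\mathfrak x-\mathfrak x')/p$ of its special fiber.

\begin{prop}\label{span}
Let $\rb\neq\rb[s]$. The vectors defined by pairs of points $V((0,r),a)$ with $a\in p\cO$ span the tangent space of $R_{\rb}/p$.
\end{prop}

\begin{proof}
Let first $\rb=\rb[s+1]$. Twisting by $\mu_{-1}$ defines an involution of the tangent space. By Lemma \ref{smooth} we obtain the tangent directions of the two curves $N'(\sigma)$. They lie in the $(-1)$-eigenspace, as the twist sends $T$ to $-T$. They are independent. Indeed, in a self-extension of $\kappa'$ to which both Serre weights lift, $T_0$ kills all $I_1$-invariants, so $T$ acts by zero.

The points $V((0,r),0)$ for $r=s$ and $r=s+p+1$ are fixed by the involution. On inertia their traces are $\beta^{r+1}+\beta^{-r-1}$, where $\beta$ is the quotient of the Lubin--Tate character of $\bQ_{p^2}$ by its conjugate. Since $\beta$ maps onto the units of norm one, these traces differ modulo $p^2$. This gives a non-zero vector in the $(+1)$-eigenspace.

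Let now $\rb=\delta\oplus\delta^{-1}$ with $\delta=\omega^j\mu_\lambda$ and $j=\pm s$. As $p\geq7$, we may choose the sign so that $2j\not\equiv-2\bmod p-1$. Let $\theta_l$ be the character $\omega^l\otimes\omega^{-l-1}$ of the finite torus. The $I_1$-invariants of $\kappa'$ are $\theta_j\oplus\theta_{-j-1}$. The characters of $\kappa'[\fm^3]$ are among those of $\pi_1'[\fm^3]\oplus\pi_2'[\fm^2]$, which have the indices
\[
j,\ j+1,\ j+2,\ -j-1,\ -j-2,\ -j-3\qquad\text{and}\qquad-j,\ -j+1,\ j-1,\ j-2.
\]
So $\theta_j$ occurs once and Lemma \ref{signature} applies.

Take a point as in (R3) with $p\nmid n$. Its Banach space representation has a unit ball lifting $\kappa'$. It contains vectors $v_l=\phi\otimes X^{n-l}Y^l$, where $\phi$ is Iwahori-fixed and
\[
\alpha v_l=\sum_{b=0}^{p-1}\begin{mat}p&b\\0&1\end{mat}\big(\phi\otimes X^{n-l}(pY-bX)^l\big)
\]
for the Frobenius eigenvalue $\alpha$ of valuation one. Hence $\max_l\|v_l\|\leq\max(p\|v_0\|,\|v_1\|)$. Together with $ev_1=v_0$ and $fv_0=npv_1+\binom n2p^2v_2+\cdots$, this gives $\|v_0\|\leq\|v_1\|$ and $\|v_l\|\leq p\|v_0\|$ for all $l$. We scale so that $\|v_1\|=1$. There are two cases.
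\begin{enumerate}
\item[(a)] $\|v_0\|=p^{-1}$. Then $v_0/p$ and all $v_l$ are integral. So $\bar v_1$ is $I_1$-invariant with character $\theta_{r-1}$, and parity forces $r\equiv-j$. Modulo $p^2$ we have $ev_1=p(v_0/p)$ and $fv_1=(n-1)pv_2$. The reductions of $v_0/p$ and $v_2$ are killed by $\fm^2$, with $f\,\ol{v_0/p}=n\bar v_1$ and $e\bar v_2=2\bar v_1$. As $\sw$ exchanges $e$ and $f$, the vector $\sw v_1$ exhibits the signature $(n,2n-2)$.
\item[(b)] $\|v_0\|=1$. Then $\bar v_0$ is $I_1$-invariant with character $\theta_r$, so $r\equiv j$. The reduction of $pv_2$ is $I_1$-invariant with character $\theta_{j-2}$, so it vanishes and $v_2$ is integral. Now $ev_0=0$ and $fv_0\equiv npv_1\bmod p^2$, while $e\bar v_1=\bar v_0$ and $f\bar v_1=0$. The signature is $(n,0)$.
\end{enumerate}
Since $j\not\equiv-j$, the class of $r$ modulo $p-1$ determines the case. In each class choose two values of $n$ which are distinct modulo $p$. The differences of the signatures are non-zero multiples of $(1,2)$ and $(1,0)$. By Lemma \ref{signature}, we get two tangent vectors with independent images in $H^1(I_1,\kappa')$. The tangent direction of $R_{\rb}(\nu_+)$ is a third non-zero vector. Its image vanishes, because the Serre weight lifts along it.
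\end{proof}

\section{A metaplectic patched module}\label{sec5}

In this section we transfer automorphic forms from the cover of a definite quaternion algebra to the algebra itself, and then apply the Taylor--Wiles--Kisin method.

\subsection{The global correspondence}
Let $F$ be a totally real field of even degree in which $p$ splits completely. Let $D/F$ be the quaternion algebra ramified exactly at the infinite places, with reduced trace $\tr$ and reduced norm $\det$. The local metaplectic covers define a double cover $\wt{\mathbf G}$ of $(D\otimes\mathbf A_f)^\times$. If $x,y$ lie in a quadratic subalgebra $F'_v$, the commutator of their lifts is the Hilbert symbol
\begin{equation}\label{commutator}
(x,y)_{F'_v}(\det x,\det y)_{F_v}=(\bar x,y)_{F'_v},
\end{equation}
see \cite[\S0.1]{KP}.

\begin{lem}
The cover $\wt{\mathbf G}$ splits over $D^\times$.
\end{lem}

\begin{proof}
It splits over the norm one group $D^1$ by \cite[\S10]{BD}, since $\operatorname{SU}(2)$ is simply connected. The group $D^1$ is perfect \cite[Chapter 9]{PR}, so this splitting is unique and its image is normal in the preimage of $D^\times$. The quotient is a central extension of the free abelian group $F_+^\times$ of totally positive elements. It suffices to show that it is abelian. Given $a,b\in F_+^\times$, choose a totally negative norm $d$ from $F(\sqrt a,\sqrt b)$. Then $a$ and $b$ are norms from the totally complex field $F(\sqrt d)$, which embeds into $D$. Now apply \eqref{commutator} and Hilbert reciprocity.
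\end{proof}

We fix a splitting and recall the local results of \cite{Fli}, see also \cite{FK}. For semisimple $x\in\GL_2(F_v)$ with $\tr x\neq0$, put $x^*=(-\det x,\tr x)_v\,\tilde x^2$, where $\tilde x$ is any lift. For every genuine test function $\tilde\phi$ there is a test function $\phi$ whose orbital integrals satisfy
\begin{equation}\label{matching}
O_x(\phi)=|\tr x|\,|\det x|^{-1/2}\,O_{x^*}(\tilde\phi)
\end{equation}
for regular $x$. By comparing Shalika germs, this also holds for $x=1$. For $v\nmid2$, the Satake isomorphisms provide such a transfer on spherical functions.

Let $\pi$ be generic and irreducible with even central character. The distribution $\tilde\phi\mapsto\tr\pi(\phi)$ vanishes if $\pi$ is induced from two odd characters. Otherwise it is a non-zero multiple of the character of an irreducible genuine $\tilde\pi$, and we write $\pi=\Sh(\tilde\pi)$. If $\pi$ is induced from even characters $\chi_1,\chi_2$, then $\tilde\pi$ is the principal series attached to $\diag(a^2,d^2)\mapsto\chi_1(a)\chi_2(d)$.

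Let $\vartheta$ be a totally odd Hecke character of finite order with values in $\cO^\times$, unramified at all finite places and trivial above $p$. By Hilbert reciprocity, $z^2\mapsto(\varepsilon^{2s}\vartheta)(z)$ defines a genuine character of the center of $\wt{\mathbf G}$ which is trivial on $F^{\times2}$. We use it as the $p$-adic central character on $\wt{\mathbf G}$, and we use $\varepsilon^{2s+1}\vartheta$ on the linear group. For weights $\nu_v=(i_v,r_v)$ at the places above $p$, put
\[
W=\bigotimes_{v\mid p}\Sym^{r_v}\otimes\psi_{\nu_v}\circ\det,\qquad W^\sharp=\bigotimes_{v\mid p}\Sym^{2r_v+1}\otimes\psi_{\nu_v}^2\circ\det.
\]
Let $\wt S(W)$ be the space of smooth genuine $D^\times$-equivariant functions $\wt{\mathbf G}\to W^*$ with the corresponding central character, and define $S(W^\sharp)$ likewise. Both are semisimple, since over $\ol L\cong\mathbf C$ they are unitary up to twist.

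\begin{prop}\label{transfer}
A representation $\bigotimes\tilde\pi_v$ occurs in $\wt S(W)$ if and only if there is a constituent of $S(W^\sharp)$ of the form $\bigotimes\Sh(\tilde\pi_v)|\det|^{1/2}$.
\end{prop}

\begin{proof}
The trace of $\tilde\phi=\bigotimes\tilde\phi_v$ on $\wt S(W)$ is $\sum_\gamma\operatorname{vol}_\gamma\tr(\gamma^{-1}|W)\,O_\gamma(\tilde\phi)$, summed over the conjugacy classes of $D^\times/F^{\times2}$. A term vanishes unless $\gamma$ commutes in the cover with its adelic centralizer. By \eqref{commutator}, this means that $\gamma$ is a square in $F(\gamma)$ at all finite places, and hence globally. The map $x\mapsto x^2$ is a bijection from the conjugacy classes of $D^\times/F^\times$ with $\tr x\neq0$ onto these classes. The volume terms differ by the constant $\operatorname{vol}(F^\times\mathbf A_{F,f}^{\times2}\backslash\mathbf A_{F,f}^\times)$.

Let $\mathrm N$ be the norm from $F$ to $\bQ$ and put $\phi'=|\det|^{-1/2}\bigotimes\phi_v$. As $\det x$ is totally positive, $\prod_{v\nmid\infty}(-\det x,\tr x)_v$ is the sign of $\mathrm N(\tr x)$. So \eqref{matching} and the product formula give
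\[
O_x(\phi')=\mathrm N(\det x/\tr x)\,O_{x^2}(\tilde\phi).
\]
On the other hand, Weyl's character formula gives
\[
\tr(x^{-1}|W^\sharp)=\mathrm N(\tr x/\det x)\tr(x^{-2}|W).
\]
In particular, elements of trace zero do not contribute to the trace formula for $S(W^\sharp)$. Thus the traces of $\tilde\phi$ and $\phi'$ agree up to a non-zero constant.

The constituents of $S(W^\sharp)$ correspond to Hilbert cusp forms, as $\dim W^\sharp>1$. So they are generic and satisfy strong multiplicity one. We separate the systems of spherical Hecke eigenvalues and conclude by linear independence of characters at the remaining places.
\end{proof}

Every genuine eigenform therefore has a Galois representation, with local-global compatibility in terms of $\Sh(\tilde\pi_v)$. We normalize it to have determinant $\varepsilon^{2s+2}\vartheta$. At a place above $p$ where the form is spherical of weight $\nu$ with $\sT$-eigenvalue $a$, it is a twist of a crystalline representation with Frobenius trace $a$. For $v(a)>0$ it is $V(\nu,a)\otimes\varepsilon^{s+1}$.

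\subsection{Patching}

\begin{prop}\label{patched}
For $\rb\in\cC_s$, there are a power series ring $R_\infty$ over $R_{\rb}$ and a compact $R_\infty$-module $M_\infty$ with a genuine action of $H$ such that:
\begin{enumerate}
\item[{\rm(i)}] $M_\infty$ is finitely generated over $R_\infty\ps{K_0}$, is projective as a compact $\cO\ps{K_0}$-module, and has the central character of $\pi_\pm^\vee$;
\item[{\rm(ii)}] for every weight $\nu$, the module $M_\infty(\nu)$ is faithful and maximal Cohen--Macaulay over $R_\infty(\nu)=R_\infty\otimes_{R_{\rb}}R_{\rb}(\nu)$, and $\sT$ acts on it as $a_p$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\rb$ is reducible, replace it by a non-split extension. By \cite[Proposition 3.2]{Cal}, \cite[Proposition 8.2.1]{Sno} and solvable base change, there are $F$ as above and a totally odd modular representation $\bar r\colon\mathscr G_F\to\GL_2(k)$ whose image contains $\SL_2(k)$, which is unramified outside $p$ and equals $\rb\otimes\omega^{s+1}$ at every place above $p$. Let $\vartheta$ be the Teichm\"uller lift of $\omega^{-2s-2}\det\bar r$.

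Fix $\mathfrak p\mid p$ and impose the weight $\nu_+$ at the other places above $p$. At $v\nmid2p$ take maximal level. At $v\mid2$ take a split compact open subgroup under which all genuine principal series with unramified lift have invariants. We localize the completed space of genuine forms at $\bar r$ and patch its dual as in \cite[\S2]{CEG1} and \cite{GN}, with no condition on the deformations above $2$.

Apart from Galois representations, the construction needs two inputs. The first is freeness over the group rings of the levels. It holds because $D^\times/F^\times$ has no element of order $p$.

The second concerns a Taylor--Wiles place $v$ with diamond group $\Delta_v$. For every contributing form, $\Sh(\tilde\pi_v)$ is an irreducible tame principal series induced from characters $\chi_1,\chi_2$ which are distinct modulo $p$. So the Jacquet module of $\tilde\pi_v$ is the sum of two four-dimensional representations of the covering torus. Each of them restricts to the compact torus as the sum of the four extensions of a character of the squares. Since $|\Delta_v|$ is odd, exactly one of the four factors through $\Delta_v$. Hence the invariants at Taylor--Wiles level are a sum of two lines, which the Hecke operator of $\diag(\varpi_v^2,1)$ separates modulo $p$. On them, the square of $\delta\in\Delta_v$ acts by $\chi_1(\delta)$ and $\chi_2(\delta)$. After composing with the automorphism $\delta\mapsto\delta^2$, this is the usual situation. In particular, the $\Delta_v$-coinvariants of the chosen summand have the same rank and the same Hecke eigenvalues as the space at the original level.

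We obtain a module over $R_{\rb}\wh\otimes R'$, where $R'$ is a power series ring over the completed tensor product of the other local deformation rings. We take its $\tilde\zeta$-eigenspace and replace $R'$ by a Noether normalization. This gives (i). The usual dimension count gives the Cohen--Macaulay property. The identity $\sT=a_p$ holds at each finite level by Proposition \ref{transfer}, and so it holds in the limit, as in \cite[\S4]{CEG1}.

The support of $M_\infty(\nu)$ is a union of components, and $R_\infty(\nu)[1/p]$ is regular. So for faithfulness it suffices to find an automorphic point on each component of $R_{\rb}(\nu)$. For the linear group, Kisin \cite[\S2.2]{Kis} proves that the patched module of minimal level has full support, this being equivalent to the Breuil--M\'ezard conjecture. Hence each component contains a point coming from a constituent of $S(W^\sharp)$ which is unramified at all finite places. By Proposition \ref{transfer}, this point comes from a genuine form of our level.
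\end{proof}

\section{The correspondence}\label{sec6}

We now combine the previous sections to prove the theorems of the introduction.

\begin{remark}\label{symmetry}
Conjugation by $\sw$ exchanges $K_0$ and $K_1$, replaces $s$ by $\frac{p-1}{2}-s$, and exchanges $\kappa_0$ and $\kappa_\infty$. Twisting by $\eta$ identifies $\cC_s$ with $\cC_{(p-1)/2-s}$ and exchanges the roles of the two irreducible members. Proposition \ref{patched} is invariant under this symmetry.
\end{remark}

\subsection{Comparing deformation rings}
On the chart $q_1\neq0$ of $\cY$, put $t=q_0/q_1$. Then $\wh\cO_{\cY,q}=\cO\ps{t-[q],z_{10},z_{11}}$. By \eqref{relations}, an $A$-module on which $x_1$ is bijective is the same as a module $m_+$ over this chart, with $t=x_1^{-1}x_0$ and $z_{1j}=y_jx_1$.

Fix $\rb\neq\rb[s]$ and write $M=M_\infty$. By (R1), we have $M(\sigma_1^-)=0$.

\begin{lem}\label{inC}
The module $M$ lies in $\fC$, and $x_1\colon m_+\to m_-$ is bijective.
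\end{lem}

\begin{proof}
The dual $M^\vee$ is a union of admissible representations. An irreducible subrepresentation contains some $\Sym^r(k^2)$ with $r\leq p-1$. By (R1) and Lemma \ref{smooth}, we have $(0,r)=\nu_\pm$ and the Hecke eigenvalue is zero. So the socle of $M^\vee$ is a sum of copies of $\pi_\pm$, and $M\in\fC$.

If $x_1$ is not surjective, Nakayama's lemma gives a non-zero continuous functional $\ell\colon m_-\to k$ killing $x_1m_+$ and $\fm_\cZ m_-$. Then $(\ell x_0,\ell)$ is a non-zero morphism $M\to\kappa_\infty^\vee$. By \eqref{presentation} this contradicts $M(\sigma_1^-)=0$.

For $\nu=(0,r)$, call $a$ \emph{good} if the smooth part of $\pi(\nu,a)$ is an irreducible principal series and $\pi(\nu,a)$ has no non-zero map to $\Pi_+$. For each $\nu$ this excludes finitely many values. By Proposition \ref{patched} (ii), the $\sT$-eigenfunctionals with good eigenvalue separate the elements of $M(\nu)$. Each of them defines a map $\pi(\nu,a)\to\Pi(M)\otimes L'$, and the closure of its image defines a torsion-free quotient of $M\otimes\cO'$. Since $M$ is projective over $K_0$ and polynomials are dense in $C(K_0,L)$, these \emph{good quotients} separate the elements of $M$.

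By Proposition \ref{length}, a good quotient has total rank at most two, and $x_1$ is surjective on it. It is not concentrated at the vertex $+$, for then it would give a sum of copies of $\Pi_+$. So it has rank $(1,1)$ and $x_1$ is bijective on it. Hence $x_1$ is injective on $m_+$.
\end{proof}

Thus $t$ is an endomorphism of $M$ commuting with $H$ and $R_\infty$.

\begin{lem}\label{pointq}
The endomorphism $t$ acts on $M(\nu_+)$ as an element of $R_{\rb}(\nu_+)$. If $q=q(\rb)\in k$ is its residue, then $R_{\rb}(\nu_+)=\cO\ps{t-[q]}$ and $m_+$ is a compact $\wh\cO_{\cY,q}$-module. The map $\rb\mapsto q(\rb)$ is a bijection $\cC_s\setminus\{\rb[s]\}\to\bar k$ sending $\rb[s+1]$ to $0$.
\end{lem}

\begin{proof}
The module $M(\nu_+)$ is free over the regular ring $R_\infty(\nu_+)$. Testing on eigenfunctionals and using Lemma \ref{family}, we get $\alpha_1(a_p)t=\alpha_0(a_p)$ on it. The elements $\alpha_i(a_p)/p$ of $\cO\ps{a_p/p-c}$ reduce modulo $p$ to linearly independent polynomials of degree at most one in $a_p/p$. So they generate the unit ideal, and $\alpha_1(a_p)/p$ is a unit. Modulo $p$, the element $t$ is therefore a M\"obius transform of $a_p/p$, with coefficients independent of $\rb$. Together with (R2), this proves the claims about the coordinate and the bijection.

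The action of $t$ on $M^\vee$ is locally finite, as it preserves the admissible subrepresentations $M^\vee[\fm_{R_\infty}^n]$. The direct summand on which $t-[q]$ is invertible contains neither $\sigma_0^+$ nor $\sigma_1^-$. It has zero socle and so vanishes. Hence $m_+$ is a compact $\wh\cO_{\cY,q}$-module. Finally, $q=0$ if and only if $\Hom(\kappa_0,M^\vee)\neq0$. By \eqref{presentation} this means that $M(\sigma_0^-)\neq0$, that is, $\rb=\rb[s+1]$.
\end{proof}

Let $R_q$ be the quotient of $\wh\cO_{\cY,q}$ acting faithfully on $m_+$, and let $N_q\in\fC$ correspond to the free $R_q$-module of rank one. The functor $N_q\wh\otimes_{R_q}-$ from compact $R_q$-modules to $\fC$ is exact and fully faithful. It sends $m_+$ to $M$ and $k$ to $\kappa_q^\vee$.

\begin{lem}\label{free}
The module $m_+$ is a product of copies of $R_q$, and $R_q$ is regular.
\end{lem}

\begin{proof}
Write \eqref{presentation} as $\cInd X_1\to\cInd X_0\to\kappa_q\to0$. We claim that $M(X_1)\to M(X_0)$ is injective. For $q=0$, it is multiplication by $a_p$ on a free module over $R_\infty(\nu_-)/p$. For $q\neq0$ we have $M(\sigma_0^-)=0$, so source and target are both isomorphic to $M(\sigma_0^+)$. This module is free of finite rank over the domain $R_\infty(\nu_+)/p$. The cokernel $\Hom(\kappa_q,M^\vee)^\vee$ is killed by $t-q$, so it is torsion. This proves the claim.

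Since $M^\vee$ is injective over $K_0$ and $I$, the claim implies $\Ext^1_H(\kappa_q,M^\vee)=0$. So $\Ext^1_{R_q}(m_+,k)=0$, and the compact module $m_+$ is projective, hence a product of copies of $R_q$.

In particular $N_q$ is a direct summand of $M$. Therefore it is projective over $K_0$, and $0\to N_q(X_1)\to N_q(X_0)\to k\to0$ is exact. The Iwasawa algebras of $K_0$ and $I$ are noetherian of finite global dimension. So $N_q(X_j)$ has a finite resolution by summands of finite sums of copies of $N_q$, which are flat over $R_q$. Thus $k$ has finite flat dimension.
\end{proof}

\begin{prop}\label{iso}
The ring $R_{\rb}$ acts on $M$ through an isomorphism $\sh\colon R_{\rb}\to R_q$, and $R_q=\wh\cO_{\cY,q}$.
\end{prop}

\begin{proof}
A good quotient with parameters $(\nu,a)$ is of the form $N_q\otimes_{\mathfrak x}\cO'$ for a point $\mathfrak x\colon R_q\to\cO'$. These points separate $R_q$, because good quotients separate $M$. The eigenfunctional on $N_q(\nu)\otimes_{\mathfrak x}\cO'$ exhibits $m_+\wh\otimes_{\mathfrak x}\cO'$ as a torsion-free $R_{\rb}$-equivariant quotient of $(M(\nu)\otimes\cO')/(\sT-a)$. As $a_p$ is \'etale and injective, $R_{\rb}$ acts on this quotient through the point $V(\nu,a)$.

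So the matrix of an element of $R_{\rb}$ on $m_+\cong\prod R_q$ is scalar at every such $\mathfrak x$, and therefore scalar. This defines $\sh$, and $\mathfrak x\circ\sh$ is the point $V(\nu,a)$.

By faithfulness in Proposition \ref{patched}, every good $\cO$-point $V((0,r),a)$ of $R_{\rb}$ comes from an $\cO$-point of $R_q$ in this way. The points used in Proposition \ref{span} can be made good without changing them modulo $p^2$, again because $a_p$ is \'etale. Hence the tangent space of $R_q/p$ maps onto the three-dimensional tangent space of $R_{\rb}/p$. Now $R_q$ is a regular quotient of $\wh\cO_{\cY,q}$ and has an $\cO$-point. So it has dimension four and equals $\wh\cO_{\cY,q}$. Finally, $\sh$ is a map of power series rings over $\cO$ which is bijective on tangent spaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} and of existence in Theorem \ref{thmB}]
The action of $A$ on the module of $N_q$ is the natural embedding $A\to M_2(\wh\cO_{\cY,q})$. It factors through $E$, so $E=A$. The only flat lifts of the simple modules are $(\cO,0)$ and $(0,\cO)$, and Proposition \ref{drinfeld} identifies them. This proves Theorem \ref{thmA}.

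By Remark \ref{symmetry}, Proposition \ref{iso} also holds for $\rb[s]$, with $q(\rb[s])=\infty$. In all cases $M$ is a product of copies of $N_q$, compatibly with $\sh$. By Proposition \ref{patched} (ii), for every weight $\nu$,
\begin{equation}\label{support}
N_q(\nu)\text{ is a finitely generated faithful $R_{\rb}(\nu)$-module on which $\sT=a_p$.}
\end{equation}
Specializing at a point $\rho$ gives the property in Theorem \ref{thmB}.
\end{proof}

\subsection{The exceptional curve}
The exceptional representations have Sen weights $\pm\frac12$, so they are not seen by any algebraic representation of $H$. We reach them through a limit of characters.

Consider continuous class functions on $K$ with central character $z\mapsto z^{-1}$. Call such a function \emph{null} if it is of the form $\Ind\phi-\Ind\phi^\sw$, where $\phi$ is a class function on the Iwahori subgroup of $G$ and $\phi\cdot\langle\det\rangle^{1/2}$ is locally constant. We write $\sim$ for equality modulo null functions.

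\begin{lem}\label{approx}
The character of $\Theta$ is a uniform limit of sums of null functions and linear combinations of the characters of the $W_\nu$.
\end{lem}

\begin{proof}
Fix $N\geq1$ and put $\mathsf d(g)=\tr(g)^2-4\det g$. We first show that, modulo $p^N$ and null functions, the character equals a continuous $\cO$-valued function $\Phi$ of trace and determinant with the following property: $\Phi(g)=0$ if $p\mid\tr g$, and also if $\mathsf d(g)$ is a square not divisible by $p^{2N}$.

Where $\mathsf d$ is a unit, the character of $\Theta$ is already of this form. It vanishes on split elements, and on elements with $p\mid\tr g$ because its central character is odd.

Suppose that $p\mid\mathsf d$ and put $d=\lfloor v(\mathsf d)/2\rfloor$. The \emph{depth} of $g$ at a lattice is the largest $n$ such that $g$ is scalar on it modulo $p^n$. Let $\mathbf 1_n$ be the indicator function of depth $n$ at the standard lattice. The character is $p-1-p\mathbf 1_0$ times a unit-valued function of trace and determinant, which we suppress.

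A vertex of depth $n<d$ has one neighbor of depth $n+1$ and $p$ neighbors of depth $n-1$. A vertex of depth $d$ has $b$ neighbors of depth $d-1$, where $b=p+1$, $p$ or $p-1$ according as $\bQ_p[g]$ is unramified, ramified or split. Taking for $\phi$ the indicator function of an edge with depths $(n-1,n)$, we get
\[
\mathbf 1_{n-1}\sim p\,\mathbf 1_n\quad(1\leq n<d),\qquad\mathbf 1_{d-1}\sim b\,\mathbf 1_d.
\]
These relations hold separately on the set $d>N$ and on each set where $d\leq N$ and $b$ are fixed. On the first set, $\mathbf 1_0\sim p^N\mathbf 1_N$. On the others, $\mathbf 1_n\sim c_n\mathbf 1_d$ with $c_d=1$ and $c_n=bp^{d-1-n}$ for $n<d$. In the non-split cases $\sum c_n$ is a unit, so $\mathbf 1_0$ is equivalent to an integral constant. In the split case $(p-1)\sum c_n-pc_0=0$, so the character is null. This constructs $\Phi$.

Put $u=\tr(g)^2/\det g-2$, so that $u^2-4=\tr(g)^2\mathsf d(g)/\det(g)^2$. We can write $\Phi=\frac{\tr}{\det}\varphi(u)$ with $\varphi\colon\bZ_p\to\cO$ continuous. If $\varphi(u)\neq0$, then $u+2$ is a unit, and $u^2-4$ is a non-square or is divisible by $p^{2N}$.

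The character of $W_{(i,r)}$ is $\frac{\tr}{\det}\eta(\det)^iU_r(u)$, where $U_r$ is the monic Chebyshev polynomial of the second kind, of degree and parity $r$. So the closed span of these characters contains $\frac{\tr}{\det}(\varphi_0(u)+\eta(\det)\varphi_1(u))$ for all continuous $\varphi_i$ of parity $s+i\frac{p-1}{2}$. We take
\[
2\varphi_i(u)=\eta(u+2)^i\varphi(u)+(-1)^s\eta(u-2)^i\varphi(-u).
\]
The resulting function is
\[
\Phi+\frac{(-1)^s}{2}\,\frac{\tr}{\det}\,\varphi(-u)\,(1+\eta(\mathsf d)).
\]
Where the second term is non-zero, $\mathsf d$ is a square unit. Then $u^2-4$ is a square, so it is divisible by $p^{2N}$, and $p^N$ divides the trace. Hence the second term vanishes modulo $p^N$.
\end{proof}

\begin{prop}\label{exceptional}
For every $\rb\in\cC_s$, the map $\sh$ identifies $R_{\rb}^{\rm exc}$ with $\wh\cO_{\cY,q}/(z_{ij})$.
\end{prop}

\begin{proof}
Put $t_q=t-[q]$ for $q\neq\infty$ and $t_\infty=1/t$. Let $\Lambda$ and $\Lambda_q$ be the $p$-adic completions of $\cO[t]_{(p)}$ and $\cO\ps{t_q}[1/t_q]$. The completed local ring of $\cY$ at the generic point of $\bP^1_k$ is a power series ring in two variables over $\Lambda$. The completion $\mathcal R_q$ of $\wh\cO_{\cY,q}\cong R_{\rb}$ at the prime $(p,z_{ij})$ is the power series ring over $\Lambda_q$ in the same variables.

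The functor $\mathcal F(V)=N'(V)\otimes_{R_{\rb}}\mathcal R_q$ is exact. By (L2) it sends lattices in finite dimensional representations of $K$ to finite free $\Lambda_q$-modules. Fix $z\in\cZ$ and let $\ell_q(V)$ be the trace of $z$ on $\mathcal F(V)$. We extend scalars where necessary.

We claim that $|\sum c_j\ell_q(V_j)|$ is at most the supremum norm of $\sum c_j\tr(-|V_j)$. Let $B$ be the image of $\cO[K]$ in $\prod\End(V_j)$. Then $\mathcal F(V)=\mathcal F(B)\otimes_BV$ for all $B$-modules $V$ of finite type. By exactness, $\mathcal F(B)$ is a finite projective $B\otimes\Lambda_q$-module. Let $\beta\in B\otimes\Lambda_q$ represent the Hattori--Stallings trace of $z$ on it. Then $\ell_q(V_j)=\tr(\beta|V_j)$, and $\beta$ is a $\Lambda_q$-linear combination of elements of $K$. This proves the claim. Moreover, $\ell_q$ kills null functions, because $\sw$ acts $R_{\rb}$-linearly on $N'$.

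Next we show that $\ell_q(W_\nu)$ lies in $\Lambda$ and is independent of $q$. By admissibility and Nakayama's lemma, $(P_+\oplus P_-)(\nu)$ is finitely generated over $A$. Tensoring it with the tautological $A$-module $\cO_\cY\oplus\cO_\cY(1)$ gives a coherent sheaf on $\cY$ whose completed stalks are the $N_q(\nu)$. Let $\Sigma_\nu$ be its reduced support. By \eqref{support} and excellence, the completed local rings of $\Sigma_\nu$ at closed points are the $R_{\rb}(\nu)$. Its completed local ring $B_\nu$ at the generic point of $\bP^1_k$ is thus finite flat over $\Lambda$, and $R_{\rb}(\nu)\otimes\mathcal R_q=B_\nu\otimes_\Lambda\Lambda_q$. By (L3), $\ell_q(W_\nu)=\tr_{B_\nu/\Lambda}(z)$, as desired.

By Lemma \ref{approx}, $\ell_q(\Theta)$ is also an element $\ell(z)\in\Lambda$ independent of $q$. For reducible $\rb$, Lemma \ref{smooth} shows that $R_{\rb}^{\rm exc}/p=R_{\rb}(\nu_+)/p$ is a smooth curve. This curve is the branch of $\bP^1_k$ at $q$, since $\Sigma_{\nu_+}$ contains $\bP^1_k$. Hence $\ell(1)=1$. It follows for every $\rb$ that the smooth curve $R_{\rb}^{\rm exc}/p$ is this branch. So $R_{\rb}^{\rm exc}=\cO\ps{t_q}$, and $\ell(z)$ is the image of $z$ in this ring.

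Thus $\ell(z)\in\Lambda$ lies in $\cO\ps{t_q}$ for every $q$. Its reduction is a rational function without poles, so it is constant. Subtracting a constant, dividing by $p$ and repeating, we find $\ell(z)\in\cO$. The equations $z_{0j}=tz_{1j}$ now force $\ell(z_{ij})=0$ for all $i,j$.
\end{proof}

\subsection{Banach space representations}

\begin{proof}[Proof of Theorem \ref{thmC} and of uniqueness in Theorem \ref{thmB}]
At a point of the exceptional curve, the $y_j$ vanish and some $x_i$ does not. So (i) follows from Proposition \ref{exceptional}.

Let $\Pi=\Pi(M)$ be absolutely irreducible and admissible, with $\pi_\pm$ in its reduction. Then some map $P_\pm\to M$ is non-zero. By irreducibility we may replace $M$ by the submodule generated by its image, so that $M\in\fC$. By admissibility, the corresponding $A$-module is finitely generated, hence finite over $\cZ$. It therefore has a finite dimensional simple quotient after inverting $p$, and by irreducibility it equals this quotient. Conversely, finite dimensional simple modules give irreducible admissible representations, cf.\ \cite[\S4]{Pas13}.

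Over the vertex of $\operatorname{Spec}\cZ[1/p]$ there are two simple modules, which give $\Pi_\pm$. Over any other point the fiber of $A$ is a $2\times2$ matrix algebra, and the point lifts uniquely to $\cY$. By properness, it specializes to a unique $q$. Together with (i) and the isomorphisms $\sh$, this proves (ii).

In (iii), the representation $\Pi(V(\nu,a))$ is irreducible by (ii) and contains $\pi(\nu,a)$. So the slopes are positive, and by Proposition \ref{length} the universal completion has reduction of length at most two. It maps onto $\Pi(V(\nu,a))$, whose reduction has length two, so the map is an isomorphism. In particular, the property in Theorem \ref{thmB} determines $q(\rb)$ and the value of $\sh$ at all good points. These are Zariski dense by the proof of Proposition \ref{iso}.
\end{proof}

We finish with local-global compatibility. Let $F$, $D$ and $\vartheta$ be as in Section \ref{sec5}. Fix $\mathfrak p\mid p$, an arbitrary level outside $p$ and weights at the other places above $p$. Let $\wh S$ be the $\tilde\zeta$-eigenspace in the Banach space of continuous genuine forms, localized at a non-Eisenstein maximal ideal, and let $\mathbf T$ be its Hecke algebra. For a point $\mathfrak x\colon\mathbf T\to L'$, let $\rho_{\mathfrak x}$ be the restriction at $\mathfrak p$ of its Galois representation, twisted by $\varepsilon^{-s-1}$.

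\begin{thm}\label{thmD}
Assume that $\rho_{\mathfrak x}$ has reduction $\rb\in\cC_s$ and is not exceptional. Then the eigenspace $\wh S[\mathfrak x]$ is a non-zero finite direct sum of copies of $\Pi(\rho_{\mathfrak x})$.
\end{thm}

\begin{proof}
Write $\wh S=\Pi(M)$ with $M$ finitely generated and projective over $\cO\ps{K_0}$. As in Lemma \ref{inC}, $M$ lies in $\fC$. So $\cZ$ acts on it in two ways: as the center of $\fC$, and through $\cZ\to\wh\cO_{\cY,q}\cong R_{\rb}\to\mathbf T$. By Proposition \ref{transfer} and Theorem \ref{thmC} (iii), the two actions agree on classical eigenforms of the weights $(0,r)$. These span a dense subspace, so the actions coincide.

Hence $m_+\oplus m_-$ is a faithful $\mathbf T$-module of finite type. Its fiber at $\mathfrak x$ is a non-zero finite dimensional module over the fiber of $A$ at $\rho_{\mathfrak x}$, which is a matrix algebra.
\end{proof}

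\end{document}
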